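\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsfonts, amssymb, booktabs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\makeatletter \renewcommand\subsection{\@startsection{subsection}{2}%
  \z@{1\linespacing\@plus.2\linespacing}{.5\linespacing}%
  {\normalfont\bfseries}}
\makeatother

\newcommand\BBC{{\mathbb C}}
\newcommand\BBP{{\mathbb P}}
\newcommand\BBQ{{\mathbb Q}}
\newcommand\BBZ{{\mathbb Z}}
\newcommand\CB{{\mathcal B}}
\newcommand\CF{{\mathcal F}}
\newcommand\CI{{\mathcal I}}
\newcommand\CJ{{\mathcal J}}
\newcommand\CO{{\mathcal O}}
\newcommand\CS{{\mathcal S}}
\newcommand\Sing{\operatorname{Sing}}
\newcommand\Sym{\operatorname{Sym}}
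\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}

\begin{document}

\title[Bounding the number of nodes]{Bounding the number of nodes of
  hypersurfaces in projective four-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Nodal hypersurfaces, Arnold number, spectral bound, polar
  varieties, Bogomolov--Miyaoka--Yau inequality}
\subjclass[2020]{Primary 14J70; Secondary 14J17, 14J30, 32S25}

\begin{abstract}
  Suppose that $Y$ is a hypersurface of degree $d\geq 6$ in complex
  projective $n$-space, where $n\geq 3$, and that the singular points of $Y$
  are isolated. Extending Miyaoka's bound for nodal surfaces, we prove that
  there are at most $\frac49 d(d-1)^{n-1}$ of them. For nodal threefolds in
  $\BBP^4$ this improves Varchenko's 1983 bound, which grows like
  $\frac{11}{24}d^4$, in every degree $d\geq 15$. It follows that the Arnold
  number does not give the asymptotic behavior of the maximal number of nodes
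  in $\BBP^4$. The proof applies Miyaoka's Chern class inequality to a small
  subsheaf of the cotangent sheaf of a polar surface of $Y$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $n$ and $d$ be integers with $n\geq 2$ and $d\geq 2$. Define $N_n(d)$ to
be the largest number of nodes (ordinary double points) on a hypersurface of
degree $d$ in $\BBP^n=\BBP^n(\BBC)$ with isolated singularities, and define
\[
\operatorname{Ar}_n(d)= \Bigl|\bigl\{\, (k_0,\dots,k_n)\in\BBZ^{n+1} \bigm|
0<k_i<d,\ k_0+\dots+k_n=\lfloor nd/2\rfloor+1 \,\bigr\}\Bigr|,
\]
the Arnold number. The determination of $N_n(d)$ is a classical problem. In
1981 Bruce~\cite{bruce} gave a general upper bound, and Arnold conjectured the
inequality
\[
N_n(d)\leq \operatorname{Ar}_n(d),
\]
which Varchenko~\cite{varchenko} deduced in 1983 from the semicontinuity of
the spectrum (see~\cite{vanstraten:spectrum} for an account). Since then it
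has been open, for each $n\geq 4$, whether the two sides are asymptotic as
$d\to\infty$. The main result of this paper, Theorem~\ref{thm:main}, gives a
negative answer for $n=4$. It implies that
\[
N_4(d)\leq \tfrac49\, d(d-1)^3\quad\text{for $d\geq 6$,}\qquad
\text{whereas}\qquad \operatorname{Ar}_4(d)=\tfrac{11}{24}\,d^4+O(d^3).
\]
Along the way we obtain an inequality, valid for all $n\geq 3$, in which each
singular point is weighted according to its type.

Varchenko's bound is attained by plane curves, by cubics in every
dimension~\cite{kalker}, and by the Burkhardt quartic in $\BBP^4$. It is
nearly attained by van Straten's quintic threefold with $130$
nodes~\cite{vanstraten:quintic}. For $n\geq 4$ it is quoted as the best known
upper bound in \cite{vanstraten:quintic} and~\cite{slvs}, and it is reproved
by another method in~\cite{cdkp}. We know of no earlier improvement of its
leading term for any $n\geq 4$. In the related setting of nodal deformations,
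Kloosterman~\cite{kloosterman} has recently recorded the expectation that
spectral bounds are seldom sharp in higher dimensions. In the other direction,
Chmutov's construction gives threefolds with $\frac7{18}d^4+O(d^3)$ nodes; see
\cite{chmutov} and~\cite{labs}.

The closest earlier work is that of Miyaoka~\cite{miyaoka84}, who showed that
$N_3(d)\leq \frac49 d(d-1)^2$ for $d\geq 4$. For surfaces with rational double
points our inequality is his, and Wahl~\cite{wahl} has treated log canonical
surface singularities. These arguments do not apply directly to a threefold,
where isolated singular points have codimension three and so do not affect the
second Chern class. We therefore pass to a polar surface $\Sigma$, that is, to
the critical locus of a general projection to $\BBP^3$. This surface contains
every singular point. Its cotangent sheaf is too large to be of use: for $n=4$
Miyaoka's inequality for $\Sigma$ only gives about $\frac{10}9d^4$ nodes. The
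new step is to use instead the subsheaf generated by the differential of the
projection. Its Chern numbers are, up to local terms, those of a surface of
degree $d$ in $\BBP^3$ multiplied by $(d-1)^{n-3}$.

The paper is arranged in the following way. The results are stated in
\S\ref{sec:state}. In \S\ref{sec:prelim} we choose coordinates, reduce
Theorem~\ref{thm:main} to the weighted inequality, and prove two general facts
about surfaces. We study the polar surface near its singular points in
\S\ref{sec:polar}, and we construct the subsheaf and finish the proof in
\S\ref{sec:bundle}. A short table comparing the two bounds is given in an
appendix.

\section{Statement of the main results}\label{sec:state}

Suppose $n\geq 3$ and $f\in\BBC[x_0,\dots,x_n]$ is homogeneous of degree
$d\geq2$. Write $f_i=\partial f/\partial x_i$, and let $V(\dots)$ denote the
subscheme of $\BBP^n$ defined by a list of forms. Set $Y=V(f)$. Throughout the
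paper we assume that the set $\Sing Y$ of common zeros of $f_0,\dots,f_n$ is
finite.

For $p\in\Sing Y$, let $\mu_p$ be the Milnor number of $Y$ at $p$, let
$\mu'_p$ be the Milnor number at $p$ of a general hyperplane section through
$p$, and set
\[
e_p=\mu_p+\mu'_p .
\]
Recall that $p$ is simple, or of type $ADE$, if in suitable local analytic
coordinates $Y$ has an equation
\[
\tilde g(z_1,z_2,z_3)+z_4^2+\dots+z_n^2=0,
\]
where the surface $\tilde g=0$ is isomorphic to $\BBC^2/G_p$ for a non-trivial
finite subgroup $G_p$ of $\SL_2(\BBC)$. In this case set
\[
\nu_p=\mu_p+1-\frac1{|G_p|}.
\]
Let $\CS$ be the set of simple singular points of $Y$ and let $\CB$ be the set
of the remaining singular points. Every singularity with Milnor number at most
$7$ is simple \cite[\S15]{agv}, and $\mu'_p\geq1$ for every singular point.
Hence
\begin{equation}\label{eq:min}
  e_p\geq 2\ \text{ and }\ \nu_p\geq\tfrac32\quad\text{for $p\in\CS$,}
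  \qquad e_p\geq 9\quad\text{for $p\in\CB$.}
\end{equation}

Our main result places no restriction on the types of the singular points.

\begin{theorem}\label{thm:main}
  Suppose $n\geq 3$ and $Y$ is a hypersurface of degree $d\geq 6$ in $\BBP^n$
  with isolated singularities. Then
  \[
  |\Sing Y|\leq \frac49\, d(d-1)^{n-1}.
  \]
\end{theorem}

It is derived from the following weighted inequality.

\begin{theorem}\label{thm:weight}
  Suppose $n\geq 3$, $Y$ is a hypersurface of degree $d\geq 5$ in $\BBP^n$
  with isolated singularities, and
  \begin{equation}\label{eq:hyp}
    \sum_{p\in\CB}e_p<d(d-1)^{n-3}(d-4)^2 .
  \end{equation}
  Then
  \[
  \sum_{p\in\CS}\nu_p+\frac23\sum_{p\in\CB}e_p\leq\frac23\,d(d-1)^{n-1}.
  \]
\end{theorem}

Now take $n=4$. There are $\binom{2d}4$ ways to write $2d+1$ as an ordered sum
of five positive integers. In $\binom{d+1}4$ of them a given summand is at
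least $d$, and no two summands can both be at least $d$. Thus
\[
\operatorname{Ar}_4(d)=\binom{2d}4-5\binom{d+1}4
=\frac{d(d-1)(11d^2-27d+22)}{24}.
\]
Subtracting the bound in Theorem~\ref{thm:main} gives the next corollary.

\begin{corollary}\label{cor:four}
  For $d\geq 6$,
  \[
  N_4(d)\leq\frac49\,d(d-1)^3
  =\operatorname{Ar}_4(d)-\frac{d(d-1)(d^2-17d+34)}{72}.
  \]
  In particular, Varchenko's bound in $\BBP^4$ is not attained for any
  $d\geq 15$, and
  \[
  \limsup_{d\to\infty}\frac{N_4(d)}{\operatorname{Ar}_4(d)}
  \leq\frac{32}{33}.
  \]
\end{corollary}

Condition~\eqref{eq:hyp} is automatic when $\CB$ is empty, and
$\nu_p=k(k+2)/(k+1)$ for a point of type $A_k$. So Theorem~\ref{thm:weight}
has the following consequence.

\begin{corollary}\label{cor:ak}
  Suppose $n\geq3$ and $Y$ is a hypersurface of degree $d\geq 5$ in $\BBP^n$
  with only simple singularities. Then the number of points of type $A_k$ on
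  $Y$ is at most
  \[
  \frac{2(k+1)}{3k(k+2)}\,d(d-1)^{n-1}.
  \]
\end{corollary}

\begin{remark}
  We do not claim that $\frac49$ is the best constant for $n=4$. Nor do we
  decide whether $N_n(d)$ and $\operatorname{Ar}_n(d)$ are asymptotic when
  $n\geq5$. The constant in Theorem~\ref{thm:main} does not decrease with $n$,
  and already $\operatorname{Ar}_5(d)/d^5$ tends to $\frac{841}{1920}$, which
  is less than $\frac49$.
\end{remark}

\section{Reductions and preliminary results}\label{sec:prelim}

We use \cite{bhpv} as a general reference for surfaces and \cite{fulton} for
intersection theory. From now on set
\[
\delta=d(d-1)^{n-3}.
\]

\subsection*{General coordinates}

Define
\[
\Lambda=V(x_0,x_1,x_2,x_3),\qquad \Sigma=V(f,f_4,\dots,f_n),
\]
\[
W=V(f,f_2,f_3,\dots,f_n),\qquad W'=\Sigma\cap V(x_0,x_1).
\]
When $n=3$, the space $\Lambda$ is empty and $\Sigma=Y$. Notice that $\Sigma$
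contains $\Sing Y$, and that $\Sigma$ does not change if $x_0,\dots,x_3$ are
replaced by independent linear combinations of themselves. On the chart
$x_0\ne0$ we write $z_i=x_i/x_0$, $g=f(1,z_1,\dots,z_n)$, and
$g_i=\partial g/\partial z_i$.

We need the following formula of Teissier
\cite[Ch.~II, Proposition~1.2]{teissier}. If $u\in\BBC\{t_1,\dots,t_n\}$ and
$u|_{t_1=0}$ both have an isolated critical point at the origin, and $u(0)=0$,
then
\begin{equation}\label{eq:teissier}
  \dim_\BBC \BBC\{t_1,\dots,t_n\}\big/
  (u,\partial u/\partial t_2,\dots,\partial u/\partial t_n)
  =\mu(u)+\mu(u|_{t_1=0}).
\end{equation}

\begin{lemma}\label{lem:gen}
  For a general choice of homogeneous coordinates the following statements
  hold.
  \begin{enumerate}
  \item $\Sigma$ is an integral, normal surface. It is a complete intersection
    of degree $\delta$ and it is smooth outside $\Sing Y$.
  \item $\Sigma\cap\Lambda=\emptyset$, so $\pi=(x_0:x_1:x_2:x_3)$ is a finite
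    morphism from $\Sigma$ to $\BBP^3$.
  \item $W$ and $W'$ are disjoint finite schemes, of lengths $\delta(d-1)^2$
    and $\delta$, respectively.
  \item If $p\in\Sing Y$, then $x_0(p)\ne0$, the section of $Y$ by the
    hyperplane $z_1=z_1(p)$ has Milnor number $\mu'_p$ at $p$, and $W$ has
    length $e_p$ at $p$.
  \item If $p\in\CS$, then the matrix
    $(\partial^2g/\partial z_i\partial z_j)_{4\leq i,j\leq n}$ is invertible
    at $p$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The partial derivatives of $f$ span a linear system without base points on
  the smooth variety $Y\setminus\Sing Y$, and $f_2,\dots,f_n$ are general
  members of it. By Bertini's theorem, away from $\Sing Y$ the scheme $\Sigma$
  is smooth of dimension two and $W$ is finite. Since $\Sing Y$ is finite,
  both are complete intersections, and their degrees are given by B\'ezout's
  theorem. A complete intersection surface is connected and Cohen--Macaulay.
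  Hence $\Sigma$ is normal and integral. This proves (1).

  A point of $\Sigma\cap\Lambda$ would be a singular point of the linear
  section $Y\cap\Lambda$, and a point of $W\cap W'$ would be a singular point
  of $Y\cap V(x_0,x_1)$. By Bertini's theorem there are no such points. The
  scheme $W'$ is the preimage under $\pi$ of a general line in $\BBP^3$, so it
  is finite of length $\delta$. This proves (2) and (3).

  The first two assertions in (4) hold because the coordinates are general,
  and the third is then~\eqref{eq:teissier}. Finally, the Hessian of $g$ at a
  simple point has rank at least $n-2$, so it is non-degenerate on a general
  subspace of dimension $n-3$. This proves (5).
\end{proof}

We assume from now on that the coordinates are as in the lemma. Parts (3) and
(4) give the familiar inequality
\begin{equation}\label{eq:class}
  \sum_{p\in\Sing Y}e_p\leq\delta(d-1)^2 .
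\end{equation}

\subsection*{Proof that Theorem~\ref{thm:weight} implies
  Theorem~\ref{thm:main}}

Suppose $d\geq6$ and set $a=\sum_{p\in\CB}e_p$.

Assume first that $a<\delta(d-4)^2$. Then Theorem~\ref{thm:weight} applies. By
\eqref{eq:min} each singular point contributes at least $\frac32$ to its
left-hand side, and so $|\Sing Y|\leq\frac49\delta(d-1)^2$.

Assume instead that $a\geq\delta(d-4)^2$. By \eqref{eq:min} and
\eqref{eq:class},
\[
|\Sing Y|\leq\frac{\delta(d-1)^2-a}2+\frac a9
\leq\delta\Bigl(\frac{(d-1)^2}2-\frac{7(d-4)^2}{18}\Bigr).
\]
Because $(d-1)^2\leq7(d-4)^2$ for $d\geq6$, the right-hand side is at most
$\frac49\delta(d-1)^2$. \qed

\subsection*{Subsheaves of the cotangent bundle}

We use two standard facts about a smooth projective surface $T$. First, if
$D^2>0$ and $D\cdot P>0$ for some nef $\BBQ$-divisor $P$, then the
$\BBQ$-divisor $D$ is big. Second, by a theorem of Bogomolov (see
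\cite{bogomolov} and \cite[\S VII.4]{bhpv}), an invertible subsheaf of
$\Omega^1_T$ is never big.

The next proposition is due to Miyaoka; see \cite{miyaoka77} and
\cite[Remark~4.18]{miyaoka84}. The determinant in our application need not be
nef, so we include a proof of the form that we need, following his method.

\begin{proposition}\label{pro:miyaoka}
  Suppose $T$ is a smooth projective surface and $\CF$ is a locally free
  subsheaf of $\Omega^1_T$ of rank two. If $c_1(\CF)$ is big, then
  $c_1(\CF)^2\leq3c_2(\CF)$.
\end{proposition}

\begin{proof}
  Let $c$ be a divisor with $\CO(c)=\det\CF$, write $c_2=c_2(\CF)$, and let
  $c=P+N$ be the Zariski decomposition. Then $P$ is nef, $N$ is effective,
  $P\cdot N=0$, $P^2>0$, and $N^2\leq0$. Set $M=\max(0,\,c_2-N^2/4)$.

  We first show that if there is a non-zero map $\CO(D)\to\CF$, then
  \begin{equation}\label{eq:line}
    D\cdot P\leq M .
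  \end{equation}
  Saturating the image does not decrease $D\cdot P$, so we may assume that the
  cokernel is $\CI(c-D)$, where $\CI$ is the ideal of a finite scheme. Then
  $c_2\geq D\cdot(c-D)$. With $D'=D-N/2$ this reads
  \[
  D\cdot P\leq c_2-N^2/4+(D')^2 .
  \]
  If \eqref{eq:line} failed, we would have $(D')^2>0$ and
  $D'\cdot P=D\cdot P>0$. Then $D'$, and hence $D$, would be big, contrary to
  Bogomolov's theorem. Notice that this argument only uses that $P$ is nef,
  $N$ is effective, and $P\cdot N=0$.

  Next, we show that if there is a non-zero map $\CO(D)\to\Sym^m\CF$, then
  \begin{equation}\label{eq:sym}
    D\cdot P\leq mM .
  \end{equation}
  At the generic point of $T$ the map is a binary form of degree $m$. Choose a
  smooth projective surface $T_1$ and a generically finite morphism $\tau$
  from $T_1$ onto $T$ such that this form splits into linear factors over
  $\BBC(T_1)$. The factors span saturated invertible subsheaves
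  $\CO(D_1),\dots,\CO(D_m)$ of $\tau^*\CF$. Their product
  $\CO(\sum D_i)\to\Sym^m\tau^*\CF$ vanishes at only finitely many points, so
  its image is saturated and contains the image of $\tau^*\CO(D)$. Thus
  $\sum D_i-\tau^*D$ is linearly equivalent to an effective divisor. Now
  $\tau^*\CF\subseteq\Omega^1_{T_1}$, and \eqref{eq:line}, applied to
  $\tau^*\CF$, $\tau^*P$, and $\tau^*N$, gives
  $D_i\cdot\tau^*P\leq(\deg\tau)M$. Summing over $i$ gives \eqref{eq:sym}.

  Finally, suppose that $c^2>3c_2$. Choose $t\in\BBQ$ with
  $\frac13<t<\frac12$ and $(1-3t+3t^2)c^2>c_2$. For $m$ with $tm\in\BBZ$, the
  Riemann--Roch theorem gives
  \[
  \chi\bigl(\Sym^m\CF\otimes\CO(-tmc)\bigr)
  =\frac{m^3}6\bigl((1-3t+3t^2)c^2-c_2\bigr)+O(m^2).
  \]
  So for large $m$ this bundle has non-zero $H^0$ or $H^2$. The dual of
  $\Sym^m\CF$ is $\Sym^m\CF\otimes\CO(-mc)$. By Serre duality, there is
  therefore a non-zero map $\CO(D)\to\Sym^m\CF$ with $D=tmc$ or
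  $D=(1-t)mc-K_T$. In both cases $D\cdot P\geq tmP^2$ when $m$ is large. Hence
  $M\geq tP^2>0$ by \eqref{eq:sym}, and so
  \[
  c_2\geq tP^2+\frac{N^2}4>\frac{P^2}3+\frac{N^2}3=\frac{c^2}3 .
  \]
  This is a contradiction.
\end{proof}

\subsection*{A finite cover}

The following lemma lets us work with ordinary vector bundles rather than
orbifold bundles. It is a special case of a construction of Mumford
\cite[\S2]{mumford}.

\begin{lemma}\label{lem:cover}
  Suppose $X$ is an integral projective surface and $\CS$ is a finite subset
  of $X$ such that for $p\in\CS$ the analytic germ $(X,p)$ is isomorphic to
  $(\BBC^2/G_p,0)$, with $G_p$ a finite subgroup of $\SL_2(\BBC)$. Then there
  are
  \begin{enumerate}
  \item finite maps of germs $q_p\colon(\BBC^2,0)\to(X,p)$ of degree $|G_p|$,
    \'etale outside the origin, for $p\in\CS$, and
  \item a normal projective surface $T'$ and a finite surjective morphism
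    $\rho\colon T'\to X$,
  \end{enumerate}
  such that whenever $\rho(y)=p\in\CS$, the germ of $\rho$ at $y$ factors as
  $q_p\circ\sigma_y$ for a finite map of germs
  $\sigma_y\colon(T',y)\to(\BBC^2,0)$.
\end{lemma}

\begin{proof}
  By Artin approximation \cite[Corollary~2.6]{artin}, the pointed varieties
  $(X,p)$ and $(\BBC^2/G_p,0)$ have a common affine \'etale neighborhood. Take
  its fiber product with $\BBC^2$ over $\BBC^2/G_p$, and let $V_p$ be the
  component containing the point $v_p$ above the base point. Then $V_p$ is a
  smooth affine surface that is quasi-finite over $X$. Let $q_p$ be the germ
  at $v_p$ of the morphism $V_p\to X$. It has the properties in (1).

  Let $L$ be a finite Galois extension of $\BBC(X)$ that contains all the
  fields $\BBC(V_p)$, and let $T'$ be the normalization of $X$ in $L$. By
  Zariski's Main Theorem, $V_p$ is an open subset of the normalization of $X$
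  in $\BBC(V_p)$, and $T'$ maps finitely onto this normalization. So the
  required factorization exists at one point of $\rho^{-1}(p)$. Since $X$ is
  normal at $p$, the Galois group is transitive on $\rho^{-1}(p)$, and so it
  exists at every such point.
\end{proof}

\section{The polar surface}\label{sec:polar}

In this section we describe $\Sigma$ near the singular points of $Y$. Set
$\Sigma^\circ=\Sigma\setminus\Sing Y$. We write $H$ for the hyperplane class
on $\Sigma$, and also for its pullback to any surface mapping to $\Sigma$.

\subsection*{The conormal form}

On $\Sigma$ the forms $f,f_4,\dots,f_n$ vanish, so Euler's identity becomes
\begin{equation}\label{eq:euler}
  x_0f_0+x_1f_1+x_2f_2+x_3f_3=0 .
\end{equation}
By the Euler sequence of $\BBP^3$, the expression
\[
\omega=f_0\,dx_0+f_1\,dx_1+f_2\,dx_2+f_3\,dx_3
\]
therefore defines a section of $\pi^*\Omega^1_{\BBP^3}(dH)$. On the chart
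$x_0\ne0$ it is $g_1dz_1+g_2dz_2+g_3dz_3$. We record two properties.

First, the zero scheme of $\omega$ is defined by the ideal sheaf $\CJ$
generated by $f_0,\dots,f_3$. It is supported on $\Sing Y$.

Second, $\omega$ is killed by the natural map
$\pi^*\Omega^1_{\BBP^3}\to\Omega^1_\Sigma$. Indeed, in affine coordinates its
image is $dg|_\Sigma$, because $g_4,\dots,g_n$ vanish on $\Sigma$, and
$dg|_\Sigma=0$.

\subsection*{Simple points}

\begin{lemma}\label{lem:simple}
  Suppose $p\in\CS$ and set $h=z_1-z_1(p)$.
  \begin{enumerate}
  \item The map $\pi$ embeds the germ $(\Sigma,p)$ in $\BBP^3$, and
    $(\Sigma,p)\cong(\BBC^2/G_p,0)$.
  \item Suppose $q\colon(\BBC^2,0)\to(\Sigma,p)$ is finite of degree $|G_p|$
    and \'etale outside the origin. Then $d(h\circ q)$ has an isolated zero at
    the origin, of multiplicity $|G_p|(e_p-\nu_p)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:gen}(5) and the Morse lemma with parameters, there are
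  local coordinates $z_1,z_2,z_3,w_4,\dots,w_n$ near $p$ in which
  \[
  g=\tilde g(z_1,z_2,z_3)+w_4^2+\dots+w_n^2 .
  \]
  The functions $g_4,\dots,g_n$ generate the same ideal as $w_4,\dots,w_n$. So
  $\pi$ identifies $(\Sigma,p)$ with the surface $\tilde g=0$ in $\BBC^3$.
  Since $\tilde g$ is stably equivalent to $g$, this surface is the rational
  double point $\BBC^2/G_p$. This proves (1).

  The critical points of $h$ on $\Sigma^\circ$ near $p$ are the points where
  $g_2=g_3=0$. These lie in the finite scheme $W$, so there are none in a
  small punctured neighborhood of $p$. Hence $d(h\circ q)$ has an isolated
  zero. Its multiplicity is the Milnor number $\tilde\mu$ of $h\circ q$.

  The function $\tilde g|_{h=0}$ is stably equivalent to $g|_{h=0}$, so the
  plane curve singularity $\tilde g=h=0$ has Milnor number $\mu'_p$. The
  Milnor fiber of $h$ on $(\Sigma,p)$ is a smoothing of this singularity, and
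  therefore has Euler characteristic $1-\mu'_p$. The Milnor fiber of
  $h\circ q$ is an unramified cover of it of degree $|G_p|$. Here we use that
  the Milnor fiber of an isolated complete intersection singularity depends
  neither on the smoothing nor on the real analytic function that defines the
  small ball (see \cite{looijenga}). Thus $1-\tilde\mu=|G_p|(1-\mu'_p)$, and
  so
  \[
  \frac{\tilde\mu}{|G_p|}=\mu'_p-1+\frac1{|G_p|}=e_p-\nu_p .\qedhere
  \]
\end{proof}

\subsection*{The remaining singular points}

Let $X\to\Sigma$ be the blow-up of the ideal that equals $\CJ$ near $\CB$ and
is trivial elsewhere, and let $Z$ be the exceptional Cartier divisor. Then $X$
is an integral projective surface. We identify $X\setminus Z$ with
$\Sigma\setminus\CB$, and we keep the name $\pi$ for the induced morphism
$X\to\BBP^3$.

Near $Z$, the forms $f_0,\dots,f_3$, divided by an equation of $Z$, define a
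morphism to $\BBP^3$. The image of $Z$ has dimension at most one, so it is
disjoint from a general line. Replace $x_0,\dots,x_3$ by general linear
combinations of themselves. This does not change $\Sigma$, $\CJ$, or $X$, and
it preserves the conclusions of Lemma~\ref{lem:gen}. It transforms
$f_0,\dots,f_3$ by a general element of $\GL_4(\BBC)$. So we may assume that
\begin{equation}\label{eq:red}
  \text{$f_2$ and $f_3$ generate the ideal of $Z$ at every point of $Z$.}
\end{equation}

\begin{lemma}\label{lem:z}
  On $X$ we have $H^2=\delta$, $H\cdot Z=0$, and $Z^2=-\sum_{p\in\CB}e_p$.
\end{lemma}

\begin{proof}
  The first equality is Lemma~\ref{lem:gen}(1), and the second holds because
  $Z$ maps to a finite subset of $\Sigma$. The forms $f_2$ and $f_3$ define
  sections of $\CO_X((d-1)H-Z)$. By \eqref{eq:red}, their common zero scheme
  is $W\setminus\CB$, which is finite and lies in the Cohen--Macaulay surface
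  $\Sigma\setminus\CB$. By Lemma~\ref{lem:gen}(3) and (4),
  \[
  \bigl((d-1)H-Z\bigr)^2=\delta(d-1)^2-\sum_{p\in\CB}e_p ,
  \]
  and the third equality follows.
\end{proof}

\section{The subsheaf defined by the projection}\label{sec:bundle}

In this section we build a rank two subsheaf of the cotangent bundle of a
smooth surface lying over $\Sigma$, we compute its Chern numbers, and we prove
Theorem~\ref{thm:weight}.

\subsection*{Construction of the bundle}

On $X\setminus\CS$ the zero scheme of $\omega$ is $Z$. So $\omega$ embeds
$\CO(Z-dH)$ as a subbundle of $\pi^*\Omega^1_{\BBP^3}$ there. Define a vector
bundle $\CF_0$ of rank two on $X\setminus\CS$ by the exact sequence
\begin{equation}\label{eq:f0}
  0\longrightarrow\CO(Z-dH)\xrightarrow{\ \omega\ }\pi^*\Omega^1_{\BBP^3}
  \longrightarrow\CF_0\longrightarrow0 .
\end{equation}
Over $\Sigma^\circ$, the differential of $\pi$ induces a map
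$\CF_0\to\Omega^1_{\Sigma^\circ}$. This map is an isomorphism wherever $\pi$
is an immersion. That is the case on a dense open set, because $\pi$ is
finite, and on a punctured neighborhood of each point of $\CS$, by
Lemma~\ref{lem:simple}(1).

By Lemma~\ref{lem:simple}(1) we may apply Lemma~\ref{lem:cover} to $X$ and
$\CS$. Let $\rho\colon T'\to X$ be the resulting cover and let $k$ be its
degree. Suppose $\rho(y)=p\in\CS$. Since $q_p$ is \'etale outside the origin,
on a punctured neighborhood of $y$ we have
\[
\rho^*\CF_0\cong\rho^*\Omega^1_{\Sigma^\circ}\cong\sigma_y^*\Omega^1_{\BBC^2}.
\]
Use this isomorphism to extend $\rho^*\CF_0$ across $y$ by
$\sigma_y^*\Omega^1_{\BBC^2}$. Doing so for all $y\in\rho^{-1}(\CS)$ gives a
holomorphic, and hence algebraic, vector bundle $\CF'$ on $T'$. Finally, let
$T\to T'$ be a resolution of singularities and let $\CF$ be the pullback of
$\CF'$ to $T$.

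\begin{lemma}\label{lem:sub}
  There is an injective map $\CF\to\Omega^1_T$.
\end{lemma}

\begin{proof}
  Away from the fibers over $\CS$, consider the differential of the morphism
  $T\to\BBP^3$. It kills the pullback of the subbundle in \eqref{eq:f0} on a
  dense open set, and hence everywhere, because $\Omega^1_T$ is torsion free.
  So it induces a map $\CF\to\Omega^1_T$ there.

  Near the fiber over $y\in\rho^{-1}(\CS)$, the bundle $\CF$ is the pullback
  of $\Omega^1_{\BBC^2}$ by a holomorphic map to $\BBC^2$, and the
  differential of that map gives a map $\CF\to\Omega^1_T$. By the chain rule
  the two definitions agree where both apply. The resulting map is generically
  an isomorphism, so it is injective.
\end{proof}

\subsection*{The Chern numbers}

\begin{proposition}\label{pro:chern}
  The bundle $\CF$ satisfies
  \begin{align*}
    c_1(\CF)\cdot H&=k\,\delta(d-4),\\
    c_1(\CF)^2&=k\Bigl(\delta(d-4)^2-\sum_{p\in\CB}e_p\Bigr),\\
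    c_2(\CF)&=k\Bigl(\delta(d^2-4d+6)-\sum_{p\in\CS}\nu_p
              -\sum_{p\in\CB}e_p\Bigr).
  \end{align*}
\end{proposition}

\begin{proof}
  Since $T\to T'$ is birational, we may compute with $\CF'$ on $T'$. By
  \eqref{eq:f0}, the line bundles $\det\CF'$ and $\rho^*\CO_X((d-4)H-Z)$ are
  isomorphic outside a finite set. Since $T'$ is normal, they are isomorphic.
  The first two formulas now follow from Lemma~\ref{lem:z}.

  To compute $c_2$ we count the zeros of a section. The form
  $x_0\,dx_1-x_1\,dx_0$ is a section of $\Omega^1_{\BBP^3}(2)$. Let $s_0$ be
  the section of $\CF_0(2H)$ that it induces. We locate the zeros of $s_0$ in
  three steps.

  First, consider the part of $\Sigma^\circ$ where $x_0\ne0$. There $s_0$ is
  the class of $dz_1$ modulo $g_1dz_1+g_2dz_2+g_3dz_3$, so it vanishes exactly
  where $g_2=g_3=0$. At such a point $g_1\ne0$, the classes of $dz_2$ and
  $dz_3$ form a local basis of $\CF_0$, and
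  \[
  s_0=-(g_2\,dz_2+g_3\,dz_3)/g_1 .
  \]
  So on this chart the zero scheme of $s_0$ is $W$. By symmetry the same holds
  where $x_1\ne0$.

  Second, consider a point where $x_0=x_1=0$, that is, a point of $W'$. It
  lies in $\Sigma^\circ$ by Lemma~\ref{lem:gen}(4). After interchanging $x_2$
  and $x_3$ if necessary, we may assume that $x_2\ne0$ there. If $f_3$
  vanished at this point, then so would $f_2$ by \eqref{eq:euler}, which is
  impossible because $W\cap W'=\emptyset$. Thus the classes of $d(x_0/x_2)$
  and $d(x_1/x_2)$ form a local basis of $\CF_0$. So near this point the zero
  scheme of $s_0$ is $W'$.

  Third, consider a point of $Z$. It lies over the chart $x_0\ne0$. The
  subbundle in \eqref{eq:f0} is spanned there by
  $(g_1dz_1+g_2dz_2+g_3dz_3)/\zeta$, where $\zeta$ is a local equation of $Z$.
  By \eqref{eq:red}, one of $g_2/\zeta$ and $g_3/\zeta$ is a unit. So $s_0$
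  does not vanish on $Z$.

  Hence $s_0$ has finitely many zeros, all in $\Sigma^\circ$, and by
  Lemma~\ref{lem:gen} their total multiplicity is
  \[
  \delta+\delta(d-1)^2-\sum_{p\in\Sing Y}e_p .
  \]
  By the projection formula, the zeros of $\rho^*s_0$ have $k$ times this
  total multiplicity.

  Now suppose $\rho(y)=p\in\CS$. Near $y$, the section $\rho^*s_0$ coincides
  with $\sigma_y^*\,d(h\circ q_p)$, where $h=z_1-z_1(p)$. So $\rho^*s_0$
  extends to a section $s$ of $\CF'(2H)$ on $T'$. By
  Lemma~\ref{lem:simple}(2), $s$ has an isolated zero at $y$ of multiplicity
  $(\deg\sigma_y)\,|G_p|\,(e_p-\nu_p)$. Because
  $\sum_{\rho(y)=p}(\deg\sigma_y)|G_p|=k$, the points over $p$ contribute
  $k(e_p-\nu_p)$ altogether.

  The surface $T'$ is normal, hence Cohen--Macaulay, and $s$ has isolated
  zeros. So $c_2(\CF'(2H))$ is the sum of their multiplicities
  \cite[Proposition~14.1]{fulton}:
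  \[
  c_2(\CF'(2H))=k\Bigl(\delta+\delta(d-1)^2-\sum_{p\in\CS}\nu_p
  -\sum_{p\in\CB}e_p\Bigr).
  \]
  On the other hand,
  \[
  c_2(\CF'(2H))=c_2(\CF')+2H\cdot c_1(\CF')+4H^2=c_2(\CF')+k\,\delta(2d-4).
  \]
  The third formula follows, since $1+(d-1)^2-(2d-4)=d^2-4d+6$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:weight}}

Suppose that $d\geq5$ and that \eqref{eq:hyp} holds. By
Proposition~\ref{pro:chern}, $c_1(\CF)^2>0$ and $c_1(\CF)\cdot H>0$. Since $H$
is nef on $T$, the class $c_1(\CF)$ is big. By Lemma~\ref{lem:sub} we may
apply Proposition~\ref{pro:miyaoka}, and we obtain
\[
0\leq\frac{3c_2(\CF)-c_1(\CF)^2}k
=2\delta(d-1)^2-3\sum_{p\in\CS}\nu_p-2\sum_{p\in\CB}e_p .
\]
Since $\delta(d-1)^2=d(d-1)^{n-1}$, this is the inequality in
Theorem~\ref{thm:weight}. By the reduction in \S\ref{sec:prelim},
Theorem~\ref{thm:main} is proved as well. \qed

\section*{Appendix}

The table compares the two upper bounds for $N_4(d)$. The bound of
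Theorem~\ref{thm:main} is the smaller one exactly when $d\geq15$.

\medskip
\begin{center}
  \begin{tabular}{r|rr}
    \toprule
    $d$ & $\operatorname{Ar}_4(d)$ & $\lfloor\frac49d(d-1)^3\rfloor$\\
    \midrule
    14 & 13650 & 13670\\
    15 & 18305 & 18293\\
    16 & 24060 & 24000\\
    20 & 61465 & 60968\\
    50 & 2671725 & 2614422\\
    100 & 44270325 & 43124400\\
    \bottomrule
  \end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{agv} V.~I. Arnold, S.~M. Gusein-Zade, and A.~N. Varchenko,
  \emph{Singularities of differentiable maps, Vol.~I}, Birkh\"auser, 1985.

\bibitem{artin} M.~Artin, Algebraic approximation of structures over complete
  local rings, \emph{Publ. Math. IH\'ES} 36 (1969), 23--58.

\bibitem{bhpv} W.~Barth, K.~Hulek, C.~Peters, and A.~Van de Ven,
  \emph{Compact complex surfaces}, second edition, Springer, 2004.

\bibitem{bogomolov} F.~A. Bogomolov, Holomorphic tensors and vector bundles on
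  projective varieties, \emph{Math. USSR Izv.} 13 (1979), 499--555.

\bibitem{bruce} J.~W. Bruce, An upper bound for the number of singularities on
  a projective hypersurface, \emph{Bull. London Math. Soc.} 13 (1981), 47--50.

\bibitem{cdkp} B.~Castor, H.~Deng, M.~Kerr, and G.~Pearlstein, Remarks on
  eigenspectra of isolated singularities, arXiv:2211.04648.

\bibitem{chmutov} S.~V. Chmutov, Examples of projective surfaces with many
  singularities, \emph{J. Algebraic Geom.} 1 (1992), 191--196.

\bibitem{fulton} W.~Fulton, \emph{Intersection theory}, second edition,
  Springer, 1998.

\bibitem{kalker} T.~Kalker, \emph{Cubic fourfolds with fifteen ordinary double
  points}, thesis, Leiden, 1986.

\bibitem{kloosterman} R.~Kloosterman, Nodal deformations of hypersurfaces with
  an ordinary $m$-fold point, arXiv:2609.18313.

\bibitem{labs} O.~Labs, Dessins d'enfants and hypersurfaces with many
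  $A_j$-singularities, \emph{J. London Math. Soc.} (2) 74 (2006), 607--622.

\bibitem{looijenga} E.~J.~N. Looijenga, \emph{Isolated singular points on
  complete intersections}, London Math. Soc. Lecture Note Ser. 77, Cambridge
  University Press, 1984.

\bibitem{miyaoka77} Y.~Miyaoka, On the Chern numbers of surfaces of general
  type, \emph{Invent. Math.} 42 (1977), 225--237.

\bibitem{miyaoka84} Y.~Miyaoka, The maximal number of quotient singularities
  on surfaces with given numerical invariants, \emph{Math. Ann.} 268 (1984),
  159--171.

\bibitem{mumford} D.~Mumford, Towards an enumerative geometry of the moduli
  space of curves, in \emph{Arithmetic and geometry, Vol.~II}, Birkh\"auser,
  1983, 271--328.

\bibitem{slvs} O.~Schmidt, O.~Labs, and D.~van Straten, A quintic hypersurface
  in $\BBP^8(\BBC)$ with many nodes, arXiv:0909.3367.

\bibitem{vanstraten:quintic} D.~van Straten, A quintic hypersurface in
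  $\BBP^4$ with 130 nodes, \emph{Topology} 32 (1993), 857--864.

\bibitem{vanstraten:spectrum} D.~van Straten, The spectrum of hypersurface
  singularities, arXiv:2003.00519.

\bibitem{teissier} B.~Teissier, Cycles \'evanescents, sections planes et
  conditions de Whitney, \emph{Ast\'erisque} 7--8 (1973), 285--362.

\bibitem{varchenko} A.~N. Varchenko, On the semicontinuity of the spectrum and
  an upper bound for the number of singular points of a projective
  hypersurface, \emph{Soviet Math. Dokl.} 27 (1983), 735--739.

\bibitem{wahl} J.~Wahl, Miyaoka--Yau inequality for normal surfaces and local
  analogues, in \emph{Classification of algebraic varieties}, Contemp. Math.
  162, Amer. Math. Soc., 1994, 381--402.

\end{thebibliography}

\end{document}
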